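\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sym}{\operatorname{sym}}
\newtheorem{Theorem}{Theorem}
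\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}

\begin{document}

\title{On the motion of a thin elastic loop immersed in a three dimensional incompressible perfect fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a closed elastic cord moving in a three dimensional incompressible perfect fluid converges, as its thickness goes to zero, to a nonlinear string driven by a Kutta--Joukowski lift. The tension of the string is the sum of the elastic tension and of a line tension created by the circulation around the cord. For a light cord the limit is the binormal flow, advected by the ambient Euler flow. No symmetry is required, and nothing is assumed about the shape of the cord at positive times.
\end{abstract}

\section{Introduction}

We study a thin deformable solid loop in a three dimensional ideal fluid, and its limit as the loop collapses to a curve. In the plane, Glass, Lacave and Sueur \cite{GLS1} proved that a shrinking rigid body with mass $m$ and circulation $\Gamma$ becomes a point obeying $mh''=\Gamma(h'-\bar u(h))^\perp$, where $\bar u$ is the ambient velocity. We look for the corresponding law in space, for a body which is free to bend and to stretch.

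We begin with the system at a fixed thickness $\eps>0$. Let $\Sigma\subset\R^2$ be a smooth, bounded, simply connected domain of area $1$ containing the origin, and let $\T:=\R/\mathbb{Z}$. The solid is a straight cord whose ends are glued together. Its reference configuration is $\Omega:=\eps\Sigma\times\T$, with points $\xi=(y,s)$, and
\[
\av{f}:=\eps^{-2}\int_\Omega f\,d\xi
\]
is the mean value over $\Omega$. The position of $\xi$ at time $t$ is $\eta(t,\xi)$. The matrix $F:=\nabla\eta$ has columns $F_1$, $F_2$ and $F_3=\partial_s\eta$. The solid fills $\cS(t):=\eta(t,\overline\Omega)$, and the fluid, of density $1$, fills $\cF(t):=\R^3\setminus\cS(t)$. The equations are
\begin{gather}
\partial_tu+(u\cdot\nabla)u+\nabla p=0,\quad \div u=0\quad\text{in }\cF(t),\label{Euler}\\
u\cdot n=u_\cS\cdot n\quad\text{on }\partial\cS(t),\qquad (u,p)\to0\quad\text{as }|x|\to\infty,\label{BC}\\
\oint_{\mathcal C}\big(u-K[\om]\big)=\Gamma\operatorname{Lk}\big(\mathcal C,\eta(t,0,\cdot)\big)\quad\text{for every closed curve }\mathcal C\subset\cF(t),\label{Circ}\\
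m_\eps\av{\partial_t^2\eta\cdot\psi}+\cW'(\eta)\psi+\kappa\av{D(\partial_t\eta):D(\psi)}
=\frac1\Gamma\int_{\partial\cS(t)}p\,(\psi\circ\eta^{-1})\cdot n\quad\text{for all }\psi\in C^\infty(\overline\Omega;\R^3).\label{Solid}
\end{gather}
Here $u_\cS:=\partial_t\eta\circ\eta^{-1}$, the normal $n$ points out of the fluid, $\om:=\curl u$ is extended by $0$ in the solid, $K:=\curl(-\Delta)^{-1}$ is the Biot--Savart operator of $\R^3$, and $\operatorname{Lk}$ is the linking number. Condition \eqref{Circ} says that the circulation around the cord is a constant $\Gamma>0$, in agreement with Kelvin's theorem.

Equation \eqref{Solid} is Newton's law for a solid of mass $\Gamma m_\eps>0$ and stored energy $\Gamma\cW$, loaded by the fluid pressure. We take
\begin{equation}\label{W}
\cW(\eta):=\av{\Phi(|F|^2)+k(\det F-1)^2}+\kappa\,\cR(\eta),
\end{equation}
where $\Phi$ is a polynomial of degree at least $3$ with $\Phi\geq0$, $\Phi'>0$, $\Phi''\geq0$ on $\R^+$, and $k>0$ is a bulk modulus. For $\kappa=0$ this is a generalized neo-Hookean law, a usual model of rubber. For $\kappa>0$ we add a viscosity, with $D(\psi):=\sym(\nabla\psi\,F^{-1})$, as well as a strain gradient energy and a short range repulsion:
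\[
\cR(\eta):=\eps^4\av{|\nabla^3\eta|^2}+\eps^{-5}\int_{\Omega\times\Omega}\Big(\frac{\min(\eps,|\xi-\xi'|)}{|\eta(\xi)-\eta(\xi')|}\Big)^{16}d\xi\,d\xi' .
\]
These additional terms serve only to construct solutions.

The initial data are a smooth orientation preserving embedding $\eta_0$ of $\overline\Omega$, a smooth velocity $\eta_1$, and a divergence-free $\om_0\in C^\infty_c(\cF(0))$. Together with $\Gamma$ they determine the initial fluid velocity $u_0$.

\medskip
We always extend $u$ by $0$ in the solid. Inside $\av{\cdot}$, functions of $(t,x)$ are evaluated at $x=\eta(t,\xi)$. We write $\nabla\phi=(\partial_j\phi_i)$ for the Jacobian matrix. A \emph{weak solution} on $[0,T]$ is a pair
\[
\eta\in L^\infty(0,T;W^{1,6}(\Omega))\cap W^{1,\infty}(0,T;L^2(\Omega)),\qquad u\in L^\infty(0,T;L^2(\R^3)),
\]
with $\eta(0)=\eta_0$, which has the four properties below. Such an $\eta$ is continuous. When $\kappa>0$ we also ask that $\eta\in L^\infty(0,T;H^3)\cap H^1(0,T;H^1)$ and $\det F>0$.
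\begin{itemize}
\item[(a)] $\partial_t1_{\cF}+\div u=0$ in the sense of distributions on $(0,T)\times\R^3$.
\item[(b)] The vorticity $\om$ belongs to $C([0,T];H^2(\R^3))$, equals $\om_0$ at $t=0$, and has compact support in the fluid region $\{(t,x):x\in\cF(t)\}$. Condition \eqref{Circ} holds for almost every $t$.
\item[(c)] Let $\phi$ be a smooth field, $O(|x|^{-2})$ at infinity with all its derivatives, and divergence-free near the closure of the fluid region. Then for almost every $t$,
\begin{equation}\label{Mom}
\Big[m_\eps\av{\partial_t\eta\cdot\phi}\Big]_0^t=\int_0^t\Big(m_\eps\av{\partial_t\eta\cdot\partial_t(\phi\circ\eta)}-\cW'(\eta)(\phi\circ\eta)-\kappa\av{D(\partial_t\eta):\nabla\phi}\Big)+\cA_t(\phi),
\end{equation}
where the action of the pressure is
\[
\cA_t(\phi):=-\frac1\Gamma\Big[\int_{\R^3}u\cdot\phi\Big]_0^t+\frac1\Gamma\int_0^t\!\!\int_{\R^3}\big(u\cdot\partial_t\phi+u\otimes u:\nabla\phi\big).
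\]
\item[(d)] For almost every $t$,
\begin{equation}\label{Energy}
E(t)+\kappa\int_0^t\av{|D(\partial_t\eta)|^2}\leq E(0),\qquad E:=\frac{m_\eps}2\av{|\partial_t\eta|^2}+\cW(\eta)+\frac1{2\Gamma}\int_{\R^3}|u|^2 .
\end{equation}
\end{itemize}
Values at $t=0$ are computed from the initial data. Classical solutions whose vorticity stays away from the solid are weak solutions. The next result, proved in the appendix, deals with the Cauchy problem.

\begin{Theorem}\label{ThmCauchy}
Let $\kappa>0$. For all initial data as above, there exist $T^*\in(0,+\infty]$ and a pair $(\eta,u)$ which is a weak solution on $[0,T]$ for every $T<T^*$, such that each $\eta(t)$ is a $C^1$ embedding. If $T^*<+\infty$, then
\[
q(t):=\|\om(t)\|_{H^2}+\dist\big(\supp\om(t),\cS(t)\big)^{-1}
\]
is unbounded on $[0,T^*)$. In particular $T^*=+\infty$ when $\om_0=0$.
\end{Theorem}

We now let $\eps\to0^+$. The parameters $\Gamma$, $k$, $\kappa$ depend on $\eps$, and we assume that
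\begin{equation}\label{Regime}
m_\eps\to m\geq0,\qquad \frac{\Gamma|\ln\eps|}{4\pi}\to\sigma\geq0,\qquad \Gamma\geq\eps^{1/40},\qquad \Gamma^{-1}\leq k\leq\eps^{-1},\qquad 0\leq\kappa\leq\Gamma ,
\end{equation}
with $m$ and $\sigma$ finite. Errors will be measured by
\[
\delta:=|m_\eps-m|+\Big|\frac{\Gamma|\ln\eps|}{4\pi}-\sigma\Big|+\Gamma|\ln\Gamma|\ \longrightarrow 0 .
\]
The energy of an incompressible cord stretched by a factor $\nu$ is
\[
w(\nu):=\Phi(\nu^2+2/\nu).
\]
It satisfies $w''>0$, and $w'(\nu)>0$ for $\nu>1$. The limit system, for a velocity $\bar u$ and a closed curve $\gamma(t,\cdot):\T\to\R^3$, is
\begin{gather}
\partial_t\bar u+(\bar u\cdot\nabla)\bar u+\nabla\bar p=0,\qquad \bar u=K[\bar\om],\qquad\bar\om=\curl\bar u\quad\text{in }\R^3,\label{LimEuler}\\
m\,\partial_t^2\gamma=\partial_s\gamma\times\big(\partial_t\gamma-\bar u(t,\gamma)\big)+\partial_s\Big(\big(\sigma+w'(|\partial_s\gamma|)\big)\frac{\partial_s\gamma}{|\partial_s\gamma|}\Big).\label{String}
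\end{gather}
We call the initial data \emph{well prepared} if $\om_0=\bar\om(0)$ and, for some $C_0$ independent of $\eps$,
\begin{equation}\label{WP}
\begin{gathered}
\|\eta_0-\gamma(0)\|_{L^\infty(\Omega)}+m_\eps\av{|\eta_1-\partial_t\gamma(0)|^2}\leq C_0\delta,\\
\cW(\eta_0)+\frac1{2\Gamma}\int_{\cF(0)}|u_0-\bar u(0)|^2\leq\int_\T\big(w(|\partial_s\gamma(0)|)+\sigma|\partial_s\gamma(0)|\big)\,ds+C_0\delta .
\end{gathered}
\end{equation}
Here is our main result.

\begin{Theorem}\label{MR}
Assume \eqref{Regime}. Let $(\bar u,\gamma)$ be a smooth solution of \eqref{LimEuler}--\eqref{String} on $[0,T]$, with $\bar\om$ compactly supported. Suppose that for all $t\in[0,T]$ the curve $\gamma(t,\cdot)$ is injective, does not meet $\supp\bar\om(t)$, and satisfies $|\partial_s\gamma|>1$.

Then well prepared data exist for small $\eps$. For any well prepared data there are $C,\eps_0>0$ such that, for $\eps\leq\eps_0$ and $T'\leq T$, every weak solution on $[0,T']$ satisfies the following for almost every $t$.
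\begin{itemize}
\item There is a shift $s_\eps(t)\in\T$ such that $\tilde\gamma(t,s):=\gamma(t,s+s_\eps(t))$ satisfies
\begin{equation}\label{CVsolid}
\|\eta(t)-\tilde\gamma(t)\|^2_{L^\infty(\Omega)}+\av{|\partial_s\eta(t)-\partial_s\tilde\gamma(t)|^2}\leq C\delta .
\end{equation}
\item If $m>0$, one can take $s_\eps=0$, and moreover $\av{|\partial_t\eta(t)-\partial_t\gamma(t)|^2}\leq C\delta$.
\item One has $\|u(t)-\bar u(t)\|_{L^2(\R^3)}^2+\|\om(t)-\bar\om(t)\|^2_{H^2(\R^3)}\leq C\Gamma$.
\end{itemize}
Finally, if $\kappa>0$, the solution given by Theorem \ref{ThmCauchy} satisfies $T^*>T$ for $\eps\leq\eps_0$.
\end{Theorem}

The first term on the right of \eqref{String} is the Kutta--Joukowski lift, acting in each normal plane of the curve. The constant $\sigma$ has no planar analogue. It is a line tension produced by the fluid, whose kinetic energy near the cord is proportional to the length of the curve. When $m_\eps=m>0$ and $\Gamma=4\pi\sigma/|\ln\eps|$ with $\sigma>0$, inertia, lift, self-induction and elasticity all survive in the limit, and $\delta$ is of order $\ln|\ln\eps|/|\ln\eps|$.

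\begin{Remark}
For $m>0$, equation \eqref{String} is a symmetrizable hyperbolic system for $(\partial_t\gamma,\partial_s\gamma)$, because $f\mapsto\sigma|f|+w(|f|)$ has a positive definite Hessian on $\{|f|>1\}$. Smooth stretched data therefore launch smooth local solutions \cite[Chapter 2]{Majda}. When $\bar u=0$ they conserve $\int_\T\big(\frac m2|\partial_t\gamma|^2+w(|\partial_s\gamma|)+\sigma|\partial_s\gamma|\big)\,ds$.
\end{Remark}

\begin{Remark}\label{RemLight}
The case $m=0$ includes solids of fixed density, for which $m_\eps$ is proportional to $\eps^2/\Gamma$. The tangential part of \eqref{String} then says that $|\partial_s\gamma|$ is independent of $s$, hence equal to the length $\ell(t)$. The normal part reads
\[
\partial_t\gamma=\bar u(t,\gamma)+\big(\sigma+w'(\ell)\big)\frac{\partial_s\gamma\times\partial_s^2\gamma}{|\partial_s\gamma|^3}\qquad\text{up to a tangential velocity.}
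\]
For $\bar u=0$ this is the binormal flow. A circle of radius $r$ travels at speed $(\sigma+w'(2\pi r))/r$, where $\sigma/r$ is the leading term of Kelvin's formula for a vortex ring.
\end{Remark}

\begin{Remark}
The circulation tends to zero because the self-induced velocity is of order $\Gamma|\ln\eps|$. This is why the curve does not act back on $\bar u$. When $\bar u=0$ and $\sigma>0$, a change of time unit turns \eqref{Regime} into the usual scaling of vortex filaments: circulation $1$ and times of order $1/|\ln\eps|$. Theorem \ref{MR} does not cover slack strings, shocks, self-intersections of $\gamma$, or vorticity touching the cord. For $\kappa=0$ it applies to every weak solution, but we do not prove that one exists.
\end{Remark}

The planar result \cite{GLS1} was extended to light bodies in \cite{GLS2}, to bounded domains in \cite{GMuS} and to several bodies in \cite{GS}. In space, the closest work is that of Glass, Meyer and Sueur \cite{GMeS}. They obtain the zero radius limit of a massive \emph{rigid} loop with fixed circulation, which is an ordinary differential equation coupled to the fluid. Meyer \cite{Meyer} considered almost rigid rings under axial symmetry. In these works the solids have finitely many degrees of freedom. For filaments made of fluid, Jerrard and Seis \cite{JSe} derived the binormal flow, assuming that the vorticity stays concentrated at all times near a curve of prescribed length and controlled geometry. For the Gross--Pitaevskii equation, solutions following a given binormal flow are constructed in \cite{DJMW}. Formal balances between lift and tension go back at least to \cite{MS,LR}, and the static passage from three dimensional elasticity to strings is due to Acerbi, Buttazzo and Percivale \cite{ABP}. We know of no earlier derivation of \eqref{String} from a fluid-solid system.

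The main difficulty is that the energy allows the cord to wrinkle and to fold. The fluid domain has no uniform regularity, so the pressure cannot be expanded on its boundary as it is for rigid bodies. We use only two facts about the flow near the cord: the solid is covered by very small balls, and the circulations outside these balls are integer multiples of $\Gamma$. They give the lift, and a one-sided bound on the momentum flux. This bound is enough to close a modulated energy estimate, in the sense of \cite{Daf,Brenier}, provided the comparison is made in Eulerian variables and with a well chosen velocity gradient on the curve. The comparison field $X$ is inspired by the one of Jerrard and Smets \cite{JSm}. The one-sided bound is a version of the product estimate of Sandier and Serfaty \cite{SS}, and rests on the ball construction of Jerrard \cite{Jer} and Sandier \cite{San}. Higher gradient regularizations such as $\cR$ are common in the theory of large deformations, see \cite{HK,BKS}.

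Section \ref{Sec:Fields} introduces the comparison fields, and Section \ref{Sec:APE} contains the bounds which are uniform in $\eps$. The pressure force is analysed in Section \ref{Sec:PF}. Theorem \ref{MR} is proved in Section \ref{Sec:Limit}, up to some lemmas and the construction of the initial data, which are gathered in Section \ref{Sec:TR}. Section \ref{Sec:App} proves Theorem \ref{ThmCauchy}.

\section{Vector fields adapted to the limit curve}\label{Sec:Fields}

Until the end of Section \ref{Sec:TR}, $(\bar u,\gamma)$ is as in Theorem \ref{MR} and $\eps$ is small. Constants $c,C>0$ do not depend on $\eps$, on $T'$ or on the weak solution.

\subsection{Notation}
We set
\[
\nu:=|\partial_s\gamma|,\qquad e:=\partial_s\gamma/\nu,\qquad \alpha:=\partial_t\nu/\nu,\qquad d(t,x):=\min\big(1,\dist(x,\gamma(t,\T))\big).
\]
We fix $d_0\in(0,1/10)$ so small that $\bar\om$ vanishes in the tube $\{d\leq5d_0\}$, and that $x=\gamma(t,s)+\zeta$, with $\zeta\perp e(t,s)$ and $|\zeta|=d$, defines smooth coordinates there. Functions of $(t,s)$ are extended to the tube independently of $\zeta$.

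The function $\nu$ is treated differently. We extend it smoothly to $[0,T]\times\R^3$, with values in $[\min\nu,\max\nu]$ and independently of $x$ for large $|x|$. If $m=0$ we take it independent of $x$ everywhere, see Remark \ref{RemLight}. We put
\[
\tau:=\sigma+w'(\nu),\qquad w^*:=\nu w'(\nu)-w(\nu),\qquad\text{so that}\quad\nabla w^*=\nu\nabla\tau .
\]

For a smooth field $Z$ in the tube, let $H_\theta(\gamma+\zeta):=\gamma+\theta\zeta$ and
\[
\cI Z(x):=\int_0^1\nabla H_\theta(x)^T\big(Z(H_\theta(x))\times\zeta\big)\,d\theta=O(d).
\]
This is the homotopy operator of the Poincar\'e lemma, acting on the flux $2$-form of $Z$. As $H_0$ takes its values in a curve, it annihilates $2$-forms. Cartan's formula thus gives
\begin{equation}\label{Poincare}
\curl\cI Z=Z\ \text{ if }\div Z=0,\qquad \curl\cI Z=Z+O(d^2)\ \text{ if }\div Z=O(d).
\end{equation}

\subsection{The comparison fields}

\begin{Lemma}\label{LemFields}
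There are smooth fields $X,Y$ on $[0,T]\times\R^3$, supported in $\{d\leq d_0\}$, such that, with $V:=\bar u+\curl Y$:
\begin{itemize}
\item[(i)] $X=e$ on the curve, and $|X|\leq1-cd^2$ everywhere;
\item[(ii)] on the curve, $V=\partial_t\gamma$ and $\sym\nabla V=S_0:=\frac\alpha2(3e\otimes e-\Id)$;
\item[(iii)] if $m=0$, then $Y=\tau X$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $N:=S_0+\partial_te\otimes e-e\otimes\partial_te$, a function of $(t,s)$, and $\tilde V:=\partial_t\gamma+N\zeta$. Since $\nu^{-1}\partial_s\partial_t\gamma=\alpha e+\partial_te=Ne$, we have $\nabla\tilde V=N$ on the curve. Hence $\tilde V$ satisfies (ii), and $\div\tilde V=O(d)$. Below, $\chi_0\in[0,1]$ is a cutoff equal to $1$ near the curve and supported in a thin enough tube.

If $m>0$, we take $X:=\chi_0(1-d^2)e$ and $Y:=\chi_0\,\cI(\tilde V-\bar u)$, and use \eqref{Poincare}.

If $m=0$, let $Z:=\tau^{-1}(\tilde V-\bar u)-\curl e$, so that $\div Z=O(d)$. On the curve, $\curl e=\nu^{-1}e\times\partial_se$, so $Z$ is parallel to $e$ there by Remark \ref{RemLight}. As $\nabla H_\theta\,e=e+O(d)$, it follows that $e\cdot\cI Z=O(d^2)$. Therefore
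\[
X:=\chi_0\big((1-Md^2)e+\cI Z\big)
\]
satisfies (i) for $M$ large. With $Y:=\tau X$, \eqref{Poincare} gives $V=\tilde V+2M\tau\,e\times\zeta+O(d^2)$. On the curve, the field $e\times\zeta$ vanishes and has a skew-symmetric gradient. This proves (ii).
\end{proof}

Differentiating $V(t,\gamma)=\partial_t\gamma$ in $s$, we find that on the curve
\begin{equation}\label{gradV}
\nabla V=S_0+A,\qquad A^T=-A,\qquad Ae=\partial_te .
\end{equation}
We write $D_t:=\partial_t+V\cdot\nabla$ and, for a vector field $Z$,
\[
\cL Z:=D_tZ+(\nabla V)^TZ .
\]

\subsection{Two pointwise inequalities}
By \eqref{gradV}, the flow of $V$ maps normal discs to normal discs at first order, and it preserves volume. It therefore respects the optimal shapes of both the vortex and the cross-section. The next two lemmas express this, for the fluid and for the solid respectively. They are proved in Section \ref{Sec:TR}.

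\begin{Lemma}\label{LemFluid}
For $a,b\in\R^3$, set
\[
P_f:=\tfrac12(|a|^2+|b|^2)-X\cdot(a\times b),\qquad Q_f:=\nabla V:(a\otimes a+b\otimes b)+\cL X\cdot(a\times b).
\]
Then $|Q_f|\leq CP_f$ for all $t,x,a,b$.
\end{Lemma}

\begin{Lemma}\label{LemSolid}
For $F\in\R^{3\times3}$, set
\[
P_s:=\Phi(|F|^2)-w'(\nu)X\cdot F_3+w^*,\qquad
Q_s:=2\Phi'(|F|^2)FF^T:\nabla V-\cL\big(w'(\nu)X\big)\cdot F_3+D_tw^* .
\]
There is $C_1>0$ such that $P_s^+:=P_s+C_1|\det F-1|$ satisfies, for all $t,x,F$,
\[
d^2+|F_3-\nu X|^2+|Q_s|\leq CP_s^+ .
\]
\end{Lemma}

\section{A priori estimates}\label{Sec:APE}

We consider a weak solution on $[0,T']$ with well prepared data. On the whole of $\R^3$ we define
\[
v:=\frac{u-\bar u}\Gamma,\qquad R:=\Gamma\,v\otimes v .
\]
Statements at a fixed time are meant for $t=0$ and for almost every $t$.

\subsection{Removing the ambient flow}
By \eqref{WP}, $E(0)\leq C/\Gamma$. Since $k\geq1/\Gamma$, \eqref{Energy} and the area formula give $|\cS(t)|\leq\eps^2\av{|\det F|}\leq C\eps^2$. By (a), $\Gamma\div v=\partial_t1_\cS$. Hence, for any fixed smooth $g$ which is $O(|x|^{-2})$ with its derivatives,
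\begin{equation}\label{Grad}
\Big|\int_0^t\!\!\int v\cdot\nabla g\Big|\leq C\eps^2/\Gamma\leq C\Gamma .
\end{equation}
Let $\phi$ be a test field which is divergence-free in $\R^3$, and insert $u=\bar u+\Gamma v$ in $\cA_t(\phi)$. The terms without $v$ cancel by \eqref{LimEuler}, and we are left with
\begin{equation}\label{Av}
\cA_t(\phi)=-\Big[\int v\cdot\phi\Big]_0^t+\int_0^t\!\!\int v\cdot\big(\partial_t\phi+(\bar u\cdot\nabla)\phi+(\nabla\phi)^T\bar u\big)+\int_0^t\!\!\int R:\nabla\phi .
\end{equation}

\subsection{Energy}
The following bound on the elastic stress is proved in Section \ref{Sec:TR}.

\begin{Lemma}\label{LemStress}
Let $U$ be a fixed smooth divergence-free field with bounded derivatives. Then
\[
\Big|\cW'(\eta)(U\circ\eta)-\av{2\Phi'(|F|^2)FF^T:\nabla U}\Big|\leq C\kappa\big(\cR(\eta)+\av{1+|F|^6}\big).
\]
\end{Lemma}

\begin{Proposition}\label{PropEnergy}
Let $U$ be $\bar u$ or $V$, let $z:=\partial_t\eta-U\circ\eta$, and
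\[
E_U:=\frac{m_\eps}2\av{|z|^2}+\cW(\eta)+\frac12\int\tr R .
\]
Then
\begin{equation}\label{EU}
[E_U]_0^t\leq\int_0^t\Big(\cW'(\eta)(U\circ\eta)-m_\eps\av{z\cdot\big(\partial_tU+((U+z)\cdot\nabla)U\big)}-\int R:\nabla\bar u\Big)-\cA_t(U-\bar u)+C\Gamma .
\end{equation}
Moreover
\begin{equation}\label{APE}
\av{|F|^6}+\int\tr R\leq C,\qquad\text{and in particular}\quad\|v\|_{L^2}\leq C\Gamma^{-1/2}.
\end{equation}
\end{Proposition}

\begin{proof}
For $\phi=\bar u$, the factor of $v$ in the second term of \eqref{Av} is $\nabla(\frac12|\bar u|^2-\bar p)$. So by \eqref{Grad},
\[
\cA_t(\bar u)=-\Big[\int v\cdot\bar u\Big]_0^t+\int_0^t\!\!\int R:\nabla\bar u+O(\Gamma).
\]
Since $\|\bar u\|_{L^2}$ is constant, we also have $[\frac1{2\Gamma}\int|u|^2]_0^t=[\int v\cdot\bar u+\frac12\int\tr R]_0^t$. We subtract \eqref{Mom} with $\phi=U$ from \eqref{Energy}, and add the identity $[\frac{m_\eps}2\av{|U|^2}]_0^t=\int_0^tm_\eps\av{U\cdot\partial_t(U\circ\eta)}$. The viscous terms contribute
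\[
\kappa\av{D(\partial_t\eta):\nabla U-|D(\partial_t\eta)|^2}\leq C\kappa\leq C\Gamma ,
\]
and \eqref{EU} follows. For $U=\bar u$, the time integrand in \eqref{EU} is at most $C(1+E_{\bar u})$ by Lemma \ref{LemStress}, and $E_{\bar u}(0)\leq C$. Gronwall's lemma gives \eqref{APE}.
\end{proof}

\subsection{Size of the solid}
Cut $\Omega$ into $O(1/\eps)$ cells $\Omega_j=\eps\Sigma\times I_j$, where the intervals $I_j$ have length between $\eps/2$ and $\eps$. By Morrey's inequality and scaling, $\eta(t,\overline{\Omega_j})$ lies in an open ball $B_j$ of radius
\[
r_j:=C\eps\Big(1+\eps^{-3}\int_{\Omega_j}|F|^6\Big)^{1/6}.
\]
With \eqref{APE} we obtain
\begin{equation}\label{Cover}
\cS(t)\subset\bigcup_jB_j,\qquad\sum_jr_j^2\leq C\eps .
\end{equation}

\subsection{Support of the vorticity}
We shall work on a time interval $[0,T'']\subset[0,T']$ on which
\begin{equation}\label{Boot}
\cS(t)\subset\{d\leq d_0\},\qquad\om=0\ \text{ in }\{d<4d_0\},\qquad\|\om-\bar\om\|_{H^2}\leq1 .
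\end{equation}

\begin{Proposition}\label{PropVort}
On $[0,T'']$ one has $\|\om-\bar\om\|_{H^2}\leq C\sqrt\Gamma$, and $\supp\om(t)$ lies within distance $C\sqrt\Gamma$ of $\supp\bar\om(t)$.
\end{Proposition}

\begin{proof}
Let $\chi(t,x)$ be a cutoff equal to $0$ for $d\leq2d_0$ and to $1$ for $d\geq3d_0$. Set $f:=\chi(u-\bar u)$, $b:=\bar u+f$ and $\tilde\om:=\om-\bar\om$. The field $u-\bar u$ is divergence-free in $\{d>d_0\}$ and harmonic in $\{d_0<d<4d_0\}$. Elliptic regularity and \eqref{APE} give
\[
\|f\|_{H^3}\leq C\big(\|\tilde\om\|_{H^2}+\sqrt\Gamma\big).
\]
Test fields supported in the fluid show that $\partial_t\om+(b\cdot\nabla)\om=(\om\cdot\nabla)b$. Thus
\[
\partial_t\tilde\om+(b\cdot\nabla)\tilde\om=(\tilde\om\cdot\nabla)b+(\bar\om\cdot\nabla)f-(f\cdot\nabla)\bar\om,\qquad\tilde\om(0)=0 .
\]
As $b$ is bounded in $H^3$, the $H^2$ estimate for transport equations yields $\|\tilde\om(t)\|_{H^2}\leq C\int_0^t(\|\tilde\om\|_{H^2}+\sqrt\Gamma)$. This gives the first claim, and $\|f\|_{L^\infty}\leq C\sqrt\Gamma$. The second claim follows by comparing the flows of $b$ and $\bar u$, which transport the two supports.
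\end{proof}

\section{Pressure force}\label{Sec:PF}

In this section $t\in[0,T'']$. We attach to the solid the vector measure $J$ defined by
\[
J(Z):=\av{Z\cdot\partial_s\eta}.
\]
It is an average of integrals along closed curves, so $\div J=0$, and its mass is bounded by \eqref{APE}. For smooth $Z(t,x)$, an integration by parts in $s$ gives
\begin{equation}\label{dJ}
[J(Z)]_0^t=\int_0^t\Big(J(\partial_tZ)+\av{\curl Z\cdot(\partial_t\eta\times\partial_s\eta)}\Big).
\end{equation}
At our level of regularity this is justified by mollifying $\eta$ in $(t,s)$.

\subsection{Circulation on small circles}
Let $\rho\geq0$ be a radially nonincreasing mollifier supported in $B(0,\Gamma^2)$, with $|\nabla\rho|\leq C\Gamma^{-8}$. Fix a point $x$ with $d(t,x)\leq d_0$ and a unit vector $\mathbf n$. Let $\mathcal C_{h,r}$ be the circle of centre $x+h\mathbf n$, radius $r$ and axis $\mathbf n$, and let $\mathcal D_{h,r}$ be the disc it bounds. We view $\rho$ as a function of $(h,r)$. For a locally integrable function $f$ and a locally integrable field $g$,
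\begin{equation}\label{Circles}
\rho*f(x)=\iint|\partial_r\rho|\Big(\int_{\mathcal D_{h,r}}f\Big)dr\,dh,\qquad
\mathbf n\cdot\curl(\rho*g)(x)=\iint|\partial_r\rho|\Big(\oint_{\mathcal C_{h,r}}g\Big)dr\,dh .
\end{equation}
The first formula is Fubini's theorem. The second follows from the first by Stokes' formula and density.

Only circles contained in $B(x,\Gamma^2)$ contribute. In this ball $K[\om]-\bar u$ is a gradient, by \eqref{Boot}. So \eqref{Circ} gives
\begin{equation}\label{Quant}
\oint_{\mathcal C}v=\operatorname{Lk}\big(\mathcal C,\eta(t,0,\cdot)\big)\in\mathbb Z\quad\text{for every closed curve }\mathcal C\subset B(x,\Gamma^2)\setminus\cS(t).
\end{equation}
Note that $v$ is harmonic, hence smooth, in this set.

\subsection{The lift}

\begin{Lemma}\label{LemJ}
If $Z$ is supported in $\{d\leq d_0\}$, then
\[
\Big|\int v\cdot\curl Z-J(Z)\Big|+\Big|\int Z\cdot\curl(\rho*v)-J(Z)\Big|\leq C\Gamma\|Z\|_{C^2}.
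\]
\end{Lemma}

\begin{proof}
Let $g:=v-K[J]$. The Biot--Savart kernel is locally in $L^{4/3}$, so $\|g\|_{L^{4/3}(B)}\leq C\Gamma^{-1/2}$ on every unit ball $B$. The curves $\eta(t,y,\cdot)$ are homotopic to each other within $\cS(t)$. By Amp\`ere's law and \eqref{Quant}, $g$ has zero circulation on each circle $\mathcal C_{h,r}\subset B(x,\Gamma^2)$ which avoids $\cS(t)$.

The pairs $(h,r)$ for which $\mathcal C_{h,r}$ meets $B_j$ lie in a square of side $2r_j$. By \eqref{Cover}, the circles of $B(x,\Gamma^2)$ which meet $\cS(t)$ therefore fill a volume at most $C\eps$. From \eqref{Circles}, H\"older's inequality and $\eps\leq\Gamma^{40}$ we get
\[
|\curl(\rho*g)|\leq C\Gamma^{-8}\,\Gamma^{-1/2}\,\eps^{1/4}\leq C\Gamma\quad\text{in }\{d\leq d_0\}.
\]
Moreover $|\curl Z-\rho*\curl Z|\leq C\Gamma^2\|Z\|_{C^2}$. Hence $|\int g\cdot\curl Z|\leq C\Gamma\|Z\|_{C^2}$, which is the first bound since $\curl K[J]=J$. The second follows from the first and from the same estimate of $\curl Z-\rho*\curl Z$.
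\end{proof}

\begin{Proposition}\label{PropLift}
For $\phi:=V-\bar u=\curl Y$, one has
\[
\cA_t(\phi)=\int_0^t\Big(\av{\phi\cdot\big(\partial_s\eta\times(\partial_t\eta-\bar u)\big)}+\int R:\nabla\phi\Big)+O(\Gamma).
\]
\end{Proposition}

\begin{proof}
The matrix $\nabla\bar u$ is symmetric on the support of $\phi$, so
\[
\partial_t\phi+(\bar u\cdot\nabla)\phi+(\nabla\phi)^T\bar u=\curl(\partial_tY+\phi\times\bar u)+\nabla(\phi\cdot\bar u).
\]
By \eqref{Grad} and Lemma \ref{LemJ}, the first two terms of \eqref{Av} add up to
\[
-[J(Y)]_0^t+\int_0^tJ(\partial_tY+\phi\times\bar u)+O(\Gamma).
\]
We conclude with \eqref{dJ}.
\end{proof}

\subsection{The line tension}
It remains to control $R$. We use the ball construction of \cite{Jer,San} in the following form, whose proof is recalled in Section \ref{Sec:TR}.

\begin{Lemma}\label{LemBalls}
Consider finitely many open discs in $\R^2$ whose radii add up to $r$, and let $\Lambda>1$. They are covered by finitely many disjoint closed discs $D_i$, whose radii add up to at most $\Lambda r$, with the following property. If $g\in L^2(D_i)$ is smooth and curl-free outside a compact subset of the union of the initial discs, and has integer circulations there, then
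\[
\int_{D_i}|g|^2\geq\frac{\ln\Lambda}{2\pi}\Big|\oint_{\partial D_i}g\Big| .
\]
\end{Lemma}

\begin{Proposition}\label{PropTension}
Let $S\in W^{1,\infty}(\R^3)$ be a field of symmetric matrices, and let $Z\in C^2$ be a vector field supported in $\{d\leq d_0\}$. Assume that
\begin{equation}\label{Pos}
S(x):(a\otimes a+b\otimes b)+Z(x)\cdot(a\times b)\geq0\quad\text{for all }x,a,b\in\R^3 .
\end{equation}
Then
\[
\int S:R+\sigma J(Z)\geq-C\delta\big(\|S\|_{W^{1,\infty}}+\|Z\|_{C^2}\big).
\]
\end{Proposition}

\begin{proof}
Let $\Lambda:=\Gamma^{19}/\eps>1$ and $\sigma':=\Gamma\ln\Lambda/(4\pi)$, so that $|\sigma'-\sigma|\leq C\delta$. Set $j:=\sigma'\curl(\rho*v)$.

\medskip\noindent
{\bf 1.} We claim that, at each point $x$ of $\{d\leq d_0\}$ and for all $a,b\in\R^3$,
\begin{equation}\label{Product}
2|j\cdot(a\times b)|\leq\tilde R:(a\otimes a+b\otimes b),\qquad\text{where }\tilde R:=\rho*R+C\Gamma\Id .
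\end{equation}
Both sides are unchanged when $a+ib$ is multiplied by a complex number of modulus one. By homogeneity, we may therefore assume that $a\perp b$, $|a|=1$ and $\beta:=|b|\in(0,1]$. Let $\mathbf n:=a\times b/\beta$.

We parametrize the plane at height $h$ by $(z_1,z_2)\mapsto x+h\mathbf n+z_1a+z_2b$. In these coordinates the field $(v\cdot a,v\cdot b)$ has the same circulations as $v$, and the area element is $\beta\,dz$. Let $r(h)$ be the sum of the radii of the balls in \eqref{Cover} which meet the plane. Then $\int r(h)\,dh\leq C\eps$. In the variable $z$, the projections of these balls lie in discs whose radii add up to $r(h)/\beta$. We apply Lemma \ref{LemBalls} to these discs; only finitely many configurations occur as $h$ varies. Back in the plane, we obtain disjoint filled ellipses which cover the section of $\cS(t)$, and whose diameters add up to at most $2\Lambda r(h)/\beta$.

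Call a circle $\mathcal C_{h,r}\subset B(x,\Gamma^2)$ good if it meets none of these ellipses. Its circulation is then the sum of the circulations around the ellipses it encloses. By \eqref{Quant} and Lemma \ref{LemBalls},
\[
\beta\Big|\oint_{\mathcal C_{h,r}}v\Big|\leq\frac{2\pi}{\ln\Lambda}\int_{\mathcal D_{h,r}}\big((v\cdot a)^2+(v\cdot b)^2\big).
\]
The other circles fill a volume at most $C\Lambda\eps/\beta=C\Gamma^{19}/\beta$. Thus \eqref{Circles} and \eqref{APE} give
\[
\beta\,|\mathbf n\cdot\curl(\rho*v)|\leq\frac{2\pi}{\ln\Lambda}\,\rho*\big((v\cdot a)^2+(v\cdot b)^2\big)+C\beta\,\Gamma^{-8}\,\Gamma^{-1/2}\big(\Gamma^{19}/\beta\big)^{1/2}.
\]
The last term is at most $C\Gamma$. Multiplying by $2\sigma'$ yields \eqref{Product}.

\medskip\noindent
{\bf 2.} Let $[j]$ be the matrix of $f\mapsto j\times f$. The quadratic form of the Hermitian matrix $\tilde R+i[j]$ at $a+ib$ equals $\tilde R:(a\otimes a+b\otimes b)+2j\cdot(a\times b)$, which is nonnegative by \eqref{Product}. By the spectral theorem, $\tilde R+i[j]$ is a sum of three matrices of the form
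\[
(a+ib)(a-ib)^T=a\otimes a+b\otimes b+i[a\times b].
\]
So \eqref{Pos} implies $S:\tilde R+Z\cdot j\geq0$ in $\{d\leq d_0\}$. Elsewhere $Z=0$ and $S\geq0$. After integration,
\[
\int S:(\rho*R)+\int Z\cdot j\geq-C\Gamma\|S\|_{L^\infty}.
\]
By \eqref{APE}, replacing $\rho*R$ with $R$ costs $C\Gamma^2\|\nabla S\|_{L^\infty}$. By Lemma \ref{LemJ}, replacing $\int Z\cdot j$ with $\sigma J(Z)$ costs $C\delta\|Z\|_{C^2}$.
\end{proof}

\subsection{Conclusion}
Define the modulated energy of the fluid by
\[
\cE_f:=\frac12\int\tr R-\sigma J(X).
\]
By Lemma \ref{LemFluid}, the forms $P_f$ and $CP_f+Q_f$ are nonnegative. Applying Proposition \ref{PropTension} to each of them, we obtain
\begin{equation}\label{FluidConcl}
\cE_f\geq-C\delta,\qquad-\int R:\nabla V-\sigma J(\cL X)\leq C|\cE_f|+C\delta .
\end{equation}

\section{Passage to the limit}\label{Sec:Limit}

\subsection{The modulated energy}
We still work on $[0,T'']$. Let $z:=\partial_t\eta-V\circ\eta$ and
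\[
\cE:=E_V-J(\tau X)+\av{w^*}=\frac{m_\eps}2\av{|z|^2}+\av{P_s+k(\det F-1)^2}+\kappa\cR(\eta)+\cE_f .
\]
Since $C_1|\det F-1|\leq k(\det F-1)^2+C_1^2\Gamma$, the first inequality of \eqref{FluidConcl} gives
\begin{equation}\label{Coerc}
0\leq\cE^+:=\frac{m_\eps}2\av{|z|^2}+\av{P_s^+}+\kappa\cR(\eta)+|\cE_f|\leq\cE+C\delta .
\end{equation}
At $t=0$, the first line of \eqref{WP} and an integration by parts in $s$ give
\[
m_\eps\av{|z|^2}\leq C\delta,\qquad J(\tau X)-\av{w^*}=\int_\T(\tau\nu-w^*)\,ds+O(\delta).
\]
As $\tau\nu-w^*=w(\nu)+\sigma\nu$, the second line of \eqref{WP} shows that $\cE(0)\leq C\delta$. Here we used that the solid contributes only $O(\eps^2/\Gamma)$ to $\int\tr R$.

\subsection{Evolution of the modulated energy}
For any field $Z$, one has $\partial_tZ+\curl Z\times V=\cL Z-\nabla(V\cdot Z)$. Since $\div J=0$, \eqref{dJ} becomes
\[
[J(Z)]_0^t=\int_0^t\Big(J(\cL Z)+\av{z\cdot(\partial_s\eta\times\curl Z)}\Big).
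\]
We use this with $Z=\tau X=\sigma X+w'(\nu)X$. We also have $[\av{w^*}]_0^t=\int_0^t\av{D_tw^*+z\cdot\nabla w^*}$, and
\[
(V-\bar u)\cdot\big(\partial_s\eta\times(\partial_t\eta-\bar u)\big)=-z\cdot\big(\partial_s\eta\times(V-\bar u)\big).
\]
Combining these identities with \eqref{EU} for $U=V$, Proposition \ref{PropLift} and Lemma \ref{LemStress}, we arrive at
\begin{equation}\label{Main}
\cE(t)\leq C\delta+\int_0^t\Big(\av{z\cdot G}-m_\eps\av{z\cdot\nabla Vz}+\av{Q_s}-\int R:\nabla V-\sigma J(\cL X)+C\kappa\cR(\eta)\Big),
\end{equation}
where
\[
G:=-m_\eps D_tV+F_3\times\big(V-\bar u-\curl(\tau X)\big)+\nabla w^* .
\]
By Lemma \ref{LemSolid} and \eqref{FluidConcl}, the terms of the integrand other than $\av{z\cdot G}$ add up to at most $C(\cE^+ +\delta)$. The limit equation enters through the remaining term.

\medskip\noindent
{\bf 1.} {\it The case $m=0$.} Here $\nabla w^*=0$, and $V-\bar u=\curl(\tau X)$ by Lemma \ref{LemFields}. So $G=-m_\eps D_tV$ and
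\[
\av{z\cdot G}\leq Cm_\eps\av{1+|z|^2}\leq C(\cE^+ +\delta).
\]

\noindent
{\bf 2.} {\it The case $m>0$.} We evaluate $G$ at $x=\gamma(t,s)$ and $F_3=\nu X=\partial_s\gamma$. At such a point $D_tV=\partial_t^2\gamma$, and $(\nabla X)^TX=0$ because $|X|$ is maximal. Hence
\[
-F_3\times\curl(\tau X)=(F_3\cdot\nabla)(\tau X)-\big(\nabla(\tau X)\big)^TF_3=\partial_s(\tau e)-\nu\nabla\tau .
\]
Since $\nabla w^*=\nu\nabla\tau$, equation \eqref{String} gives at this point
\[
G=-m_\eps\partial_t^2\gamma+\partial_s\gamma\times(\partial_t\gamma-\bar u)+\partial_s(\tau e)=(m-m_\eps)\partial_t^2\gamma .
\]
Now $G$ is affine in $F_3$, with bounded Lipschitz coefficients. So everywhere
\[
|G|\leq C\big(d+|F_3-\nu X|+|m-m_\eps|\big).
\]
By Lemma \ref{LemSolid} and $m_\eps\geq m/2$, we again find $\av{z\cdot G}\leq C(\cE^+ +\delta)$.

\medskip
In both cases \eqref{Coerc}, \eqref{Main} and Gronwall's lemma give $\cE^+\leq C\delta$ on $[0,T'']$. In particular
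\begin{equation}\label{Eulerian}
\av{m_\eps|z|^2+d^2+|\partial_s\eta-\nu X|^2}\leq C\delta .
\end{equation}

\subsection{Convergence of the solid and of the fluid}
Fix $t$. By \eqref{Eulerian} there is $y_0\in\eps\Sigma$ such that $\eta(t,y_0,\cdot)$ is absolutely continuous and satisfies $\int_\T(d^2+|\partial_s\eta-\nu X|^2)\,ds\leq C\delta$. So there are $s_0$ and $s_\eps$ such that
\[
|\eta(t,y_0,s_0)-\gamma(t,s_0+s_\eps)|\leq C\sqrt\delta .
\]
The curve $\tilde\gamma(t,\cdot)$ is an integral curve of the Lipschitz field $\nu X$. Gronwall's lemma in the variable $s$ gives $|\eta(t,y_0,s)-\tilde\gamma(t,s)|\leq C\sqrt\delta$ for all $s$. This extends to all $y$, because $r_j\leq C\sqrt\eps$ by \eqref{Cover}. Using \eqref{Eulerian} once more, we obtain \eqref{CVsolid}.

Suppose that $m>0$. Then $\partial_t(\eta-\gamma)=z+V\circ\eta-V\circ\gamma$, and Gronwall's lemma in time gives
\[
\av{|\eta-\gamma|^2+|\partial_t\eta-\partial_t\gamma|^2}\leq C\delta .
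\]
Thus $\|\tilde\gamma-\gamma\|_{L^2(\T)}\leq C\sqrt\delta$. As $\gamma(t,\cdot)$ is an embedding, $|s_\eps|\leq C\sqrt\delta$, and \eqref{CVsolid} holds with $s_\eps=0$. The estimates on the fluid are \eqref{APE} and Proposition \ref{PropVort}.

It remains to remove \eqref{Boot}. These conditions hold with some margin at $t=0$. The map $\eta$ is continuous, $\om$ is continuous in $H^2$, and the support of $\om$ moves continuously, since $u$ is Lipschitz near it. On any interval $[0,T'']$ where \eqref{Boot} holds, \eqref{CVsolid} and Proposition \ref{PropVort} improve it to
\[
\cS(t)\subset\{d\leq C\sqrt\delta\},\qquad\om=0\ \text{ in }\{d<5d_0-C\sqrt\Gamma\},\qquad\|\om-\bar\om\|_{H^2}\leq C\sqrt\Gamma ,
\]
with $C$ independent of $T''$. For small $\eps$ we may therefore take $T''=T'$. Finally, \eqref{Boot} bounds the quantity $q$ of Theorem \ref{ThmCauchy} uniformly in $T'$, which excludes $T^*\leq T$. Together with Section \ref{Sec:Data}, this proves Theorem \ref{MR}. \qed

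\section{Technical results}\label{Sec:TR}

We will use the following identity, valid for a unit vector $f$:
\begin{equation}\label{Alg}
|a|^2+|b|^2-2f\cdot(a\times b)=(a\cdot f)^2+|b-f\times a|^2 .
\end{equation}

\subsection{Proof of Lemma \ref{LemFluid}}
By homogeneity we assume $|a|^2+|b|^2=1$. Then $\theta^2:=P_f\geq\frac12(1-|X|)\geq cd^2$. As $Q_f$ is bounded, only points close to the curve matter. There the unit field $f:=X/|X|$ satisfies $X-f=O(d^2)$. Since $D_t$ is tangent to the surface swept by the curve in space-time, we also have $\cL X-\cL f=O(d^2)$. It is therefore enough to bound the form $Q$ obtained from $Q_f$ by replacing $X$ with $f$.

By \eqref{Alg}, $(a,b)=(a_0,b_0)+O(\theta)$, where $a_0:=a-(a\cdot f)f$ and $b_0:=f\times a_0$. By \eqref{gradV}, $\cL f=\alpha e$ on the curve. Hence the coefficients of $Q$ differ by $O(d)$ from those of
\[
Q_0(a,b):=\frac\alpha2\Big(3(a\cdot f)^2+3(b\cdot f)^2-|a|^2-|b|^2+2f\cdot(a\times b)\Big).
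\]
By \eqref{Alg} again, $Q_0(a,b)=O(\theta^2)$ and $Q_0(a_0,b_0)=0$. Moreover $\div V=0$ and $|f|=1$, so
\[
Q(a_0,b_0)=|a_0|^2\big(-f\cdot\nabla Vf+f\cdot\cL f\big)=0 .
\]
Consequently $(Q-Q_0)(a,b)=O(d\theta)=O(\theta^2)$. \qed

\subsection{Proof of Lemma \ref{LemSolid}}
For $|F|$ large, $P_s\geq c\,\Phi(|F|^2)$, which dominates the left hand side. So we assume that $F$ is bounded. If $|\det F-1|\geq1/2$, it suffices to take $C_1$ large. We thus assume $|\det F-1|\leq1/2$, so that $r:=|F_3|\geq c$. Let $f:=F_3/r$.

\medskip\noindent
{\bf 1.} {\it Lower bound.} Let $I(r):=r^2+2/r$. By \eqref{Alg},
\[
|F|^2=I(r)+\frac2r(\det F-1)+(F_1\cdot f)^2+|F_2-f\times F_1|^2 .
\]
Since $\Phi$ is convex and $w=\Phi\circ I$,
\[
P_s\geq\Phi'(I(\nu))\Big(|F|^2-I(\nu)-I'(\nu)(r-\nu)+I'(\nu)\,r\,(1-X\cdot f)\Big).
\]
We have $I''\geq2$, $I'(\nu)\geq c$ because $\nu>1$, and $2(1-X\cdot f)=1-|X|^2+|f-X|^2$. For $C_1$ large, it follows that $P_s^+\geq c\,\theta^2$, where
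\[
\theta^2:=(r-\nu)^2+d^2+|f-X|^2+(F_1\cdot f)^2+|F_2-f\times F_1|^2+|\det F-1| .
\]
This controls $d^2+|F_3-\nu X|^2$. It remains to show that $|Q_s|\leq C\theta^2$ when $\theta$ is small.

\medskip\noindent
{\bf 2.} {\it The optimal states.} Let $\mathcal M$ be the compact manifold of the triples $(t,\gamma(t,s),F)$ such that
\[
F=(\nu^{-1/2}n_1,\ \nu^{-1/2}n_2,\ \nu e),\qquad(n_1,n_2,e)\text{ a direct orthonormal frame}.
\]
If $\theta$ is small, then $F_3=\nu e+O(\theta)$, $F_1\cdot e=O(\theta)$, $F_2=e\times F_1+O(\theta)$, and $\nu|F_1|^2=\det F+O(\theta)=1+O(\theta)$. So $(t,x,F)$ is within distance $C\theta$ of $\mathcal M$.

Let $\varpi:=2\Phi'(I(\nu))/\nu$ and $\tilde P:=P_s-\varpi(\det F-1)$. This function vanishes on $\mathcal M$, and so do its first derivatives. Indeed, on $\mathcal M$, the cofactor matrix of $F$ is $(\nu^{1/2}n_1,\nu^{1/2}n_2,\nu^{-1}e)$, and $w'(\nu)=2\Phi'(I(\nu))(\nu-\nu^{-2})$, which gives $\partial_F\tilde P=0$. Also $\nabla_{t,x}\tilde P=-\frac12\nu w'(\nu)\nabla_{t,x}|X|^2=0$ there.

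\medskip\noindent
{\bf 3.} {\it Invariance.} We have $Q_s=\mathcal VP_s$, where $\mathcal V:=D_t+(\nabla V\,F):\partial_F$. The vector field $\mathcal V$ is tangent to $\mathcal M$. To see this, fix $s$ and transport the frame by $\partial_tn_i=An_i$. By \eqref{gradV}, $(n_1,n_2,e)$ remains a direct orthonormal frame, and the corresponding matrix solves $\partial_tF=\nabla V\,F$ along $\gamma(\cdot,s)$.

A tangent vector field preserves the functions which vanish to second order on $\mathcal M$. Hence $|\mathcal V\tilde P|\leq C\theta^2$. Finally $\mathcal V\det F=\det F\,\div V=0$, so that
\[
Q_s=\mathcal V\tilde P+(\det F-1)D_t\varpi=O(\theta^2).
\]
This ends the proof. \qed

\subsection{Proofs of Lemmas \ref{LemStress} and \ref{LemBalls}}

\begin{proof}[Proof of Lemma \ref{LemStress}]
In the direction $U\circ\eta$, the variation of $F$ is $\nabla U\,F$ and that of $\det F$ is zero. So only $\kappa\cR$ has to be estimated. The variation of the repulsion term is at most $16\|\nabla U\|_{L^\infty}$ times this term. By the chain rule and Young's inequality, the variation of the other term is at most
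\[
C\eps^4\av{|\nabla^3\eta|^2+|\nabla^2\eta|^3+|F|^6}.
\]
On each cell $\Omega_j$, the Gagliardo--Nirenberg inequality reads
\[
\|\nabla F\|_{L^3}\leq C\|\nabla^2F\|_{L^2}^{1/2}\|F\|_{L^6}^{1/2}+C\eps^{-1}\|F\|_{L^3}.
\]
Taking cubes and summing over the cells gives $\av{|\nabla^2\eta|^3}\leq C\av{|\nabla^3\eta|^2+|F|^6+\eps^{-3}|F|^3}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemBalls}]
Whenever two closed discs meet, replace them by a disc which contains both and whose radius is the sum of their radii. When all the discs are disjoint, dilate them about their centres by a common factor until two of them touch. Repeat these operations until the product of the dilation factors equals $\Lambda$.

During a dilation by a factor $\lambda$, a disc with circulation $N\in\mathbb Z$ sweeps an annulus on which, by the Cauchy--Schwarz inequality,
\[
\int|g|^2\geq\frac{N^2}{2\pi}\ln\lambda\geq\frac{|N|}{2\pi}\ln\lambda .
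\]
All these annuli are disjoint. At each stage, the circulations of the discs contained in a final disc $D_i$ add up to that of $D_i$. Summing over the stages gives the result.
\end{proof}

\subsection{Existence of well prepared data}\label{Sec:Data}
All the limit quantities are taken here at $t=0$. Choose a smooth periodic direct orthonormal frame $(n_1,n_2,e)$ along the curve, and set
\[
\eta_0(y,s):=\gamma(s)+\nu(s)^{-1/2}\big(y_1n_1(s)+y_2n_2(s)\big),\qquad\eta_1:=V\circ\eta_0 .
\]
For small $\eps$, these maps $\eta_0$ are uniformly bi-Lipschitz embeddings, with $|F|^2=\nu^2+2/\nu+O(\eps)$, $\det F=1+O(\eps)$ and $\cR(\eta_0)\leq C$. The first line of \eqref{WP} is clear, and $\cW(\eta_0)\leq\int_\T w(\nu)\,ds+C\Gamma$ by \eqref{Regime}.

In $\cF(0)$ we write $u_0-\bar u=\Gamma H+\nabla\varphi$. Here $H$ is the harmonic field tangent to the boundary with circulation $1$, and $\varphi$ is harmonic with $\partial_n\varphi=(V-\bar u)\cdot n$.

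The field $H$ has the least $L^2$ norm among the curl-free fields with the same circulations. One such field is the Biot--Savart field of the curve $\gamma$, whose modulus is $(2\pi d)^{-1}+O(|\ln d|)$ near the curve \cite[Chapter 7]{MB}. Since $\cF(0)\subset\{d\geq c\eps\}$, we get
\[
\|H\|^2_{L^2}\leq\frac{|\ln\eps|}{2\pi}\int_\T\nu\,ds+C .
\]
The field $\nabla\varphi$ has the least $L^2$ norm among the divergence-free fields with the same normal trace. Let $\chi_\eps$ be a cutoff at scale $\eps$, equal to $1$ near the solid. By \eqref{Poincare}, $\curl(\chi_\eps\cI(V-\bar u))$ is such a field. It is bounded, and supported in a set of volume $O(\eps^2)$. So $\|\nabla\varphi\|_{L^2}\leq C\eps$, and the second line of \eqref{WP} follows.

\section{Appendix. Proof of Theorem \ref{ThmCauchy}}\label{Sec:App}

All the parameters are now fixed, with $\kappa>0$, and constants may depend on them. We discretize the solid by Galerkin's method and keep the exact Euler equations in the fluid.

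\subsection{Admissible configurations}
Let $\cU$ be the open subset of $C^1(\overline\Omega;\R^3)$ formed by the injective maps with $\det\nabla\eta>0$ on $\overline\Omega$. The energy $\cW$ is the sum of a continuous quadratic form on $H^3$ and of a smooth function on $\cU$.

\begin{Lemma}\label{LemCompact}
A subset of $\cU\cap H^3$ on which $\cW(\eta)+\|\eta\|_{L^2}$ is bounded is relatively compact in $\cU$.
\end{Lemma}

\begin{proof}
Such a set is bounded in $H^3\subset C^{1,1/2}$. Let $\eta\in C^{1,1/2}$ be a limit point in $C^1$. By Fatou's lemma, its repulsion energy is finite. Let $r$ be small. If $\eta$ were not injective, the integrand of this energy would exceed $cr^{-16}$ on a set of measure $cr^6$, which is impossible.

Suppose that $\nabla\eta(\xi_0)f=0$ with $|f|=1$. The domain $\Omega$ contains a ball of radius $3r^2$ at distance $O(r^2)$ from $\xi_0$. For $\xi$ in the concentric ball of radius $r^2$ and $\xi'\in B(\xi+r^2f,r^3)$, we have $|\eta(\xi)-\eta(\xi')|\leq Cr^3$. So the integrand exceeds $cr^{-16}$ on a set of measure $cr^{15}$, which is again impossible.
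\end{proof}

\subsection{Velocity and pressure}
Fix $\vartheta\in C^\infty_c(\eps\Sigma)$ with $\av\vartheta=1$, and let $J_\vartheta(Z):=\av{\vartheta\,Z\cdot\partial_s\eta}$. Given $\eta\in\cU$, a velocity $\partial_t\eta$ and a vorticity $\om$, the fluid velocity is
\[
u=u^b+\nabla\varphi,\qquad u^b:=K[\om+\Gamma J_\vartheta],
\]
where $\varphi$ is harmonic in $\cF$, vanishes at infinity, and satisfies $\partial_n\varphi=(u_\cS-u^b)\cdot n$. The field $u^b$ is harmonic near $\partial\cS$.

For $\eta$ close to some $\eta_*\in\cU$, a linear extension operator extends $\eta\circ\eta_*^{-1}$ to a $C^1$ diffeomorphism $\Psi_\eta$ of $\R^3$, affine in $\eta$. We use it to pull back the variational form of the Neumann problem. By the Lax--Milgram theorem, $\nabla(\varphi\circ\Psi_\eta)\in L^2$ is a smooth function of
\begin{equation}\label{Dep}
\big(\eta,\ \partial_t\eta|_{\partial\Omega},\ \om\big)\in\cU\times L^2(\partial\Omega)\times L^2 ,
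\end{equation}
affine in the last two variables, as long as $\supp\om$ stays in a fixed compact set away from the solid. In the same way, the trace inequality $\|\varphi\|_{L^2(\partial\cS)}\leq C\|\nabla\varphi\|_{L^2(\cF)}$ and Korn's inequality $\|\psi\|_{H^1}\leq C(\|D(\psi)\|_{L^2}+\|\psi\|_{L^2})$ hold uniformly on compact subsets of $\cU$.

Consider a smooth motion $\eta(t)$, and suppose that $\om$ solves
\begin{equation}\label{VortEq}
\partial_t\om+(u\cdot\nabla)\om=(\om\cdot\nabla)u .
\end{equation}
Then $\partial_tu^b=g-\nabla\pi$, where $g:=u\times\om+\Gamma u_\cS\times J_\vartheta$ and $\Delta\pi=\div g$. Hence \eqref{Euler}--\eqref{Circ} hold with
\[
p=\pi-\partial_t\varphi-\tfrac12|u|^2 .
\]
For $\psi=\psi(t,\xi)$, let $\phi$ be an extension of $\psi\circ\eta^{-1}$ with compact support, vanishing near $\supp\om$. Set
\[
\Pi(\psi):=\int_{\partial\cS}p\,\phi\cdot n,\qquad\mathcal B(\psi):=\int_{\partial\cS}\varphi\,\phi\cdot n .
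\]
The transport formula gives
\[
\frac d{dt}\mathcal B(\psi)=\int_{\partial\cS}\big(\partial_t(\varphi\phi)+\div(\varphi\phi)\,u_\cS\big)\cdot n .
\]
Moreover $u\otimes u-\frac12|u|^2\Id$ is divergence-free where $\om=0$. Using $u\cdot n=u_\cS\cdot n$, we deduce that
\begin{equation}\label{Pi}
\Pi(\psi)=-\frac d{dt}\mathcal B(\psi)+\mathcal B(\partial_t\psi)+\mathcal N(\psi),
\end{equation}
where
\[
\mathcal N(\psi):=\int_\cF\big(u\otimes u-\tfrac12|u|^2\Id\big):\nabla\phi+\int_{\partial\cS}\Big(\varphi\big(u_\cS\div\phi-(u_\cS\cdot\nabla)\phi\big)+\pi\phi-(u^b\cdot\phi)u_\cS\Big)\cdot n .
\]

\subsection{Approximate solutions}
Let $(\mathcal H_N)$ be increasing finite dimensional subspaces of $C^\infty(\overline\Omega;\R^3)$, containing $\eta_0$ and $\eta_1$, whose union is dense in $H^3$. We look for $\eta(t)\in\mathcal H_N\cap\cU$ and $\om$ which solve \eqref{VortEq}, and \eqref{Solid} for $\psi\in\mathcal H_N$. By \eqref{Pi}, the latter reads
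\begin{equation}\label{Gal}
\frac d{dt}\mathcal P(\psi)=\Gamma^{-1}\mathcal N(\psi)-\cW'(\eta)\psi-\kappa\av{D(\partial_t\eta):D(\psi)},\qquad\mathcal P(\psi):=m_\eps\av{\partial_t\eta\cdot\psi}+\Gamma^{-1}\mathcal B(\psi).
\end{equation}
We can write
\[
\mathcal P=\mathsf M[\eta]\,\partial_t\eta+\mathsf b[\eta,\om],
\]
where $\mathsf M[\eta]:H^1\to(H^1)'$ and $\mathsf b[\eta,\om]\in(H^1)'$ depend smoothly on their arguments. By Green's formula the added mass is nonnegative, so $(\mathsf M[\eta]\psi)(\psi)\geq m_\eps\av{|\psi|^2}$.

Thus \eqref{Gal} is an ordinary differential equation for $(\eta,\mathcal P|_{\mathcal H_N})$, which is locally Lipschitz in these unknowns and in $\om\in L^2$. Near $\supp\om$, the field $u-K[\om]$ is harmonic, and it is a locally Lipschitz function of the same variables in every $C^l$ norm. The classical iteration scheme, with bounds on $\om$ in $H^3$ and contraction in $L^2$ (see \cite[Chapter 2]{Majda}), therefore gives a local smooth solution $(\eta_N,u_N)$.

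Since $\frac d{dt}\frac12\int_\cF|u|^2=-\Pi(\partial_t\eta)$, this solution satisfies \eqref{Energy} with equality. On bounded time intervals, Lemma \ref{LemCompact} then keeps $\eta_N$ in a compact subset of $\cU$. With Korn's inequality, we get bounds independent of $N$ for
\begin{equation}\label{Bounds}
\eta_N\ \text{in }L^\infty H^3,\qquad\partial_t\eta_N\ \text{in }L^\infty L^2\cap L^2H^1,\qquad u_N\ \text{in }L^\infty L^2 .
\end{equation}

Let $q_N$ be the quantity $q$ for this solution, and let $M>q(0)$ be an integer. As long as $t+q_N(t)\leq M$, the field $u_N$ is bounded in $H^3$ in a neighbourhood of fixed size of $\supp\om_N$. So this support moves by a uniformly Lipschitz flow, and $\frac d{dt}\|\om_N\|_{H^3}\leq C_M(1+\|\om_N\|_{H^3})$. The solution can thus be continued up to the first time $T_N^M$ at which $t+q_N(t)=M$. Up to this time, $\eta_N$ in $C^1$, $\om_N$ in $H^2$, and $q_N$ are equicontinuous in $t$.

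By a diagonal extraction, $T_N^M\to T^M$ for each $M$, and $0<T^M<T^{M+1}$ by equicontinuity. Set $T^*:=\sup_MT^M$. After a further extraction, for each $T<T^*$ we have $\eta_N\to\eta$ in $C([0,T];\cU)$ and $\om_N\to\om$ in $C([0,T];H^2)$, and the supports of the vorticities converge. In particular $T^M+q(T^M)=M$, which gives the continuation criterion of Theorem \ref{ThmCauchy}.

\subsection{Compactness of the velocities}
Fix $T<T^*$. By \eqref{Bounds} and the trace inequalities, on $[0,T]$,
\begin{equation}\label{BN}
|\mathcal B_N(\psi)|\leq C\|\psi\|_{H^{3/4}},\qquad|\mathcal N_N(\psi)|\leq C\big(1+\|\partial_t\eta_N\|_{H^1}\big)\|\psi\|_{C^1}.
\end{equation}
So $\mathcal P_N(t)$ stays in a compact subset of $(H^1)'$. By \eqref{Gal}, $\mathcal P_N(\psi)$ is bounded in $H^1(0,T)$ as $N\to\infty$, for each fixed $\psi\in\bigcup_l\mathcal H_l$. By Ascoli's theorem, a subsequence of $\mathcal P_N$ converges in $C([0,T];(H^1)')$.

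It follows that $\mathsf M[\eta]\partial_t\eta_N$ converges strongly in $L^2(0,T;(H^1)')$, and its limit must be $\mathsf M[\eta]\partial_t\eta$. Pairing the difference with $\partial_t\eta_N-\partial_t\eta$, we find that $\partial_t\eta_N\to\partial_t\eta$ in $L^2L^2$. By interpolation this convergence holds in $L^2H^{3/4}$, so the traces converge. By the continuous dependence on \eqref{Dep}, $u_N\to u$ in $L^2((0,T)\times\R^3)$, where $u$ is the velocity associated with $(\eta,\partial_t\eta,\om)$. Properties (a) and (b) follow, and (d) holds by lower semicontinuity.

\subsection{The limit equation}
Let $\mathcal X$ be the space of the $\psi\in L^2(0,T;H^3)\cap H^1(0,T;H^{3/4})$ with $\psi(T)=0$. For $\psi\in\mathcal X$, define
\begin{align*}
\mathcal G_N(\psi)&:=-m_\eps\av{\eta_1\cdot\psi(0)}+\int_0^T\Big(-m_\eps\av{\partial_t\eta_N\cdot\partial_t\psi}+\cW'(\eta_N)\psi+\kappa\av{D(\partial_t\eta_N):D(\psi)}\Big),\\
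\mathcal K_N(\psi)&:=\mathcal B_N(\psi)|_{t=0}+\int_0^T\big(\mathcal B_N(\partial_t\psi)+\mathcal N_N(\psi)\big),
\end{align*}
where $D$ is computed with $\eta_N$. The linear forms $\mathcal G_N-\Gamma^{-1}\mathcal K_N$ are uniformly bounded on $\mathcal X$, and vanish when $\psi$ takes its values in $\mathcal H_N$. By density they tend to zero at every $\psi\in\mathcal X$.

Let $\phi$ be a test field as in (c) with $\phi(T)=0$, and take $\psi:=\phi\circ\eta\in\mathcal X$. By weak convergence, $\mathcal G_N(\psi)$ tends to the same expression with $\eta$ in place of $\eta_N$. Next, $\psi_N:=\phi\circ\eta_N$ tends to $\psi$ in $L^2C^1\cap H^1H^{3/4}$. So $\mathcal K_N(\psi)-\mathcal K_N(\psi_N)\to0$ by \eqref{BN}. For large $N$, the field $\phi$ is divergence-free in the fluid domain of $\eta_N$. Hence \eqref{Pi} and the Euler equations give
\[
\mathcal K_N(\psi_N)=\int_0^T\Pi_N(\psi_N)=\int u_0\cdot\phi(0)+\int_0^T\!\!\int\big(u_N\cdot\partial_t\phi+u_N\otimes u_N:\nabla\phi\big).
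\]
The strong convergence of $u_N$ allows us to pass to the limit here. Replacing $\phi$ by its products with cutoff functions of time, we obtain \eqref{Mom} for almost every $t$. This is (c), and Theorem \ref{ThmCauchy} is proved. \qed

\end{document}
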